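# Sticky Kakeya under the convex Wolff axioms in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wang and Zakharov proved that a sticky family of tubes in $\mathbb R^4$ obeying the convex Wolff axioms has a union of nearly full volume. We prove this in $\mathbb R^d$ for every $d$. It follows from a sharp multiplicity bound that needs no regularity assumption and tests only concentration in planks. We also deduce a projection theorem for polynomial families of linear maps.

## 1. Introduction

Write $d=n+1$. A point $X=(a,b)\in\mathbb R^n\times\mathbb R^n$ represents the line $\{(\pi_zX,z)\}$, where $\pi_zX=a+zb$. For $X\in[-1,1]^{2n}$, the associated $\delta$-tube is
$$T_X=\{(x,z):|z|\le1,\ |x-\pi_zX|\le\delta\}.$$
A family $\mathbb T$ is *$(\alpha,K)$-AD-regular* if, for $T\in\mathbb T$ and $\delta\le\rho\le1$, the number of its tubes in the $\rho$-neighbourhood of $T$ is within a factor $K$ of $(\rho/\delta)^\alpha$. A shading $Y(T)\subset T$ is *$\lambda$-dense* if $\sum|Y(T)|\ge\lambda\sum|T|$.

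**Theorem A.** *Let $n\ge1$, $0<t\le2$ and $\epsilon>0$. There is $\eta>0$ such that the following holds for small $\delta$. Let $\mathbb T$ be an $(nt,\delta^{-\eta})$-AD-regular family of $\delta$-tubes in $\mathbb R^{n+1}$. Suppose every convex set $\mathcal K$ contains at most $\delta^{-\eta}|\mathcal K|^t\,\#\mathbb T$ of them. Then every $\delta^\eta$-dense shading satisfies*
$$\Big|\bigcup_{T\in\mathbb T}Y(T)\Big|\ge\delta^{\epsilon+n\max(1-t,0)}.$$

The case $t=1$ is the sticky Kakeya estimate under the convex Wolff axioms.

### Previous results

For $t=1$, Theorem A was proved in $\mathbb R^3$ by Wang and Zahl [1, 2], and in $\mathbb R^4$ by Wang and Zakharov [3, Theorem 1.2], who left higher dimensions open. In $\mathbb R^3$, all $t$ are covered by the case $s=1$ of [3, Theorem 1.1]. Lai, Pang, Sethi and Wang [4] proved a convex Wolff estimate for planes of codimension two. For direction-separated sticky families in high dimensions, Kulkarni [5] obtained dimension $0.6037d+O(1)$.

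A recent OpenAI manuscript on local smoothing [6] implies the Kakeya conjecture for direction-separated tubes in every dimension. Theorem A assumes nothing about directions, and I know of no deduction of it from that result. The two problems behave differently over other fields. Over $\mathbb F_{p^2}$ the direction-separated statement is true [7], whereas the Heisenberg example (see [8]) refutes the Wolff-axiom statement. We do not use [6].

### What is new

Theorem A is new for all $d\ge5$. It follows from the next theorem, which is more general than [3, Theorem 1.2] already in $\mathbb R^4$.

Let $|E|_\rho$ be the $\rho$-covering number of $E$, let $E^{(\rho)}$ be its $\rho$-neighbourhood, and let $B_R$ be the ball of radius $R$ about $0$. A set $L\subset\mathbb R^{2n}$ satisfies the *plank condition $(\delta,\beta,K)$* if
$$\big|L\cap\big(X_0+B_R\cap(W\times W)^{(\rho)}\big)\big|_\rho\le K(R/\rho)^{\dim W+\beta}\tag{1}$$
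for all $\delta\le\rho\le R\le1$, all $X_0$, and all linear subspaces $W\subset\mathbb R^n$.

**Theorem B.** *Let $n\ge1$, $\beta\ge0$ and $\epsilon>0$. There is $\eta>0$ such that the following holds for small $\delta$. Let $L\subset[-1,1]^{2n}$ be $\delta$-separated and satisfy the plank condition $(\delta,\beta,\delta^{-\eta})$. Let $Z_X\subset\delta\mathbb Z\cap[-1,1]$ satisfy $\sum_{X\in L}\#Z_X\ge\delta^{\eta-1}\#L$. Then*
$$\big|\{(\pi_zX,z):X\in L,\ z\in Z_X\}\big|_\delta\ge\delta^{\beta+\epsilon}\,\delta^{-1}\#L .$$

The exponent is sharp. If equality holds in (1), then the lines in that plank, after rescaling, have multiplicity $\gtrsim(R/\rho)^\beta$.

**Theorem C.** *Let $z\mapsto\Pi_z$ be a polynomial map from $\mathbb R^p$ to the linear maps $\mathbb R^N\to\mathbb R^n$, with $\bigcap_z\ker\Pi_z=\{0\}$. Given $\beta\ge0$ and $\epsilon>0$, there is $\eta>0$ such that the following holds for small $\delta$. Let $E\subset[-1,1]^N$ be $\delta$-separated, and suppose that*
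$$|E\cap\mathcal K|_\rho\le\delta^{-\eta}(R/\rho)^\beta\max_{z\in[0,1]^p}|\Pi_z\mathcal K|_\rho\tag{2}$$
*for all $\delta\le\rho\le R\le1$ and all convex $\mathcal K$ of diameter at most $R$. Then for $z\in[0,1]^p$ outside a set of measure at most $\delta^\eta$, every $E'\subset E$ with $\#E'\ge\delta^\eta\#E$ satisfies $|\Pi_zE'|_\delta\ge\delta^{\beta+\epsilon}\#E$.*

The projection theorems in [9, 10] allow general Frostman sets but require a non-degenerate family of maps. Theorem C requires no curvature or transversality, and instead imposes (2) at all scales.

We do not treat shadings of dimension $s<1$, so the rest of [3, Theorem 1.1] is not extended here.

### Method

As in [1, 3], we pass to an extremal configuration. The slopes through a point then lie in a translate of a subspace $U$, which moves with the height $z$. We show that this motion is polynomial, one coordinate at a time. Polynomial motion forces too many lines into a plank.

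The induction uses a higher-order version of the "second additive relation" of [3]. The main new ingredient is Proposition 1, which replaces the projection theorems used there. Its proof combines a finite-dimensionality argument with the halving argument of Hyers [11]. Halving plays a similar role in the sum-product proof of Guth, Katz and Zahl [12].

## 2. Conventions

We work with sequences of counterexamples. All objects depend on a suppressed index, and $\delta\to0$. *Fixed* means independent of the index. Limits are taken along one non-principal ultrafilter, and assertions are understood to hold for a set of indices in that ultrafilter.

We write $A\lesssim B$ for $A\le CB$ with $C$ fixed, and $A\lessapprox B$ for $A\le\delta^{-o(1)}B$. An event is *dense* if its probability is $\gtrapprox1$.

An estimate that holds for every sequence of choices of a parameter holds uniformly in that parameter: take a nearly worst choice at each index. Countably many conditions with $o(1)$ errors can be imposed together, by letting the number imposed grow slowly.

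We use the following standard facts.

* **Balog–Szemerédi–Gowers and Plünnecke–Ruzsa** [13]. If a finite set $S$ in an abelian group has $\gtrapprox(\#S)^3$ additive quadruples, then some $S'\subset S$ has $\#S'\gtrapprox\#S$ and $\#(jS'-jS')\lessapprox\#S$ for each fixed $j$. Here $jS'$ is the $j$-fold sumset.
* **Van der Corput and sublevel estimates** [14, Chapter VIII]. Let $p(s)=\sum_{j\le D}p_js^j$. On a fixed interval, $|\int e^{ip}|\lesssim(\max_{j\ge1}|p_j|)^{-1/D}$. The set $\{|p|\le\rho\max_j|p_j|\}$ consists of $O(1)$ intervals of length $\lesssim\rho^{1/D}$.
* **Esseen's inequality** [13]. A probability measure $\mu$ on $\mathbb R^N$ gives each $\rho$-ball mass $\lesssim\rho^N\int_{|\chi|\le1/\rho}|\hat\mu(\chi)|\,d\chi$.

Random variables take finitely many values unless stated otherwise. We write $h$ and $\iota$ for the limits of Shannon entropy $H$ and mutual information $I$, each divided by $\log(1/\delta)$. For a vector $Y$, $[Y]_u$ is the grid cube of side $\delta^u$ containing it.

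We write $A\prec B$ if $h(A\mid B)=0$. This holds whenever $B$ leaves $\lessapprox1$ possibilities for $A$. In particular, it does not matter that our grids are not nested.

## 3. A rigidity proposition

Fix $N,r,D\ge1$ and $\gamma>0$. A bounded random vector $\varphi\in\mathbb R^r$ is *$\gamma$-spread at scale $\delta$* if
$$\mathbb P(|\lambda\varphi-t|\le\rho)\lessapprox\rho^\gamma$$
for all unit row vectors $\lambda$, all $t$, and all $\rho\ge\delta$.

Let $\varphi$ be such a vector, and let $\tau$ be an independent random variable. Let $s=s(\tau)\in[-1,1]$ lie in each $\delta$-interval with probability $\lessapprox\delta$. Let $f(\tau)\in\mathbb R^r$ be a row vector with $|f|\lessapprox1$. Finally, let $V(s)=\sum_{j=1}^Ds^jV_j$, where the $V_j$ are $N\times r$ matrices with
$$\|V_j\|\lessapprox1,\qquad\max_j|\lambda V_j|\gtrapprox|\lambda|\quad(\lambda\in\mathbb R^N).\tag{3}$$
Let $\nu$ be the law of $(V(s)\varphi,f(\tau)\varphi)\in\mathbb R^{N+1}$, and let $\bar\nu$ be the law of $V(s)\varphi$.

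**Proposition 1.** *There is $q=q(N,D,\gamma)$ with the following properties.*

(a) *$\bar\nu^{*q}$ gives every $\delta$-ball mass $\lessapprox\delta^N$.*

(b) *Suppose $\nu^{*3q}$ gives some $\delta$-ball mass $\gtrapprox\delta^N$. Then there are a fixed $\alpha>0$ and a row vector $\Lambda$, with $|\Lambda|\lessapprox1$, such that $|f(\tau)-\Lambda V(s)|\le\delta^\alpha$ on a dense event.*

**Proof of (a).** Add to $s$ independent uniform noise of size $\delta$. This moves $V(s)\varphi$ by $\lessapprox\delta$ and gives $s$ a density $\lessapprox1$. Let $\varphi'$ be an independent copy of $\varphi$. By Cauchy–Schwarz, for $1\le|\chi|\le1/\delta$,
$$|\widehat{\bar\nu}(\chi)|^2\lessapprox\mathbb E\int_{-2}^2e^{i\chi V(s)(\varphi-\varphi')}\,ds\lessapprox|\chi|^{-\gamma/2}+|\chi|^{-1/(2D)}.$$
For the second inequality, (3) shows that some coefficient of the phase is $\gtrapprox|\chi|^{1/2}$, except with probability $\lessapprox|\chi|^{-\gamma/2}$. Take $q$ large and apply Esseen's inequality. ∎

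For (b), call a set *small* if its $\delta$-covering number is $\lessapprox1$. Call a function $g$ between Euclidean spaces *almost additive* if $g(B_\delta)$ is small and, for every $R\lessapprox1$, we have $|g|\lessapprox1$ on $B_R$ and the set
$$\{g(x+y)-g(x)-g(y):x,y\in B_R\}$$
is small. This property survives linear combinations with coefficients $\lessapprox1$ and composition with linear maps of norm $\lessapprox1$.

For fixed $0<u\le1$, call a function $g$ *$u$-negligible* if $|g(B_1)|_{\delta^u}\lessapprox1$. If $g$ is almost additive on $\mathbb R^k$ and $R\lessapprox1$, then:

* **(F1)** Every fixed iterated sum or difference set of $g(B_R)$ has $\delta$-covering number $\lessapprox\delta^{-k}$.
* **(F2)** If $E\subset B_R$, $|E|_\delta\gtrapprox\delta^{-k}$ and $|g(E)|_{\delta^u}\lessapprox1$, then $|g(B_{R'})|_{\delta^u}\lessapprox1$ for every $R'\lessapprox1$.

For (F1), cover the domain by $\delta$-balls. For (F2), take a maximal disjoint family of translates of $E^{(\delta)}$ by points of $B_{R'}$. It has $\lessapprox1$ members, and the corresponding translates of $E^{(\delta)}-E^{(\delta)}$ cover $B_{R'}$.

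**Proof of (b).**

*Step 1: an almost additive function.* Round $\nu$ to the $\delta$-grid and put $\mu=\nu^{*q}$. By (a), $\max\mu\lessapprox\delta^N$. By hypothesis, $\mu^{*3}(y)\gtrapprox\delta^N$ for some $y$. Let $S=\{\mu\ge\mu^{*3}(y)/6\}$, so that $\#S\lessapprox\delta^{-N}$.

Triples in $S^3$ contribute at least half of $\mu^{*3}(y)$, so $\gtrapprox\delta^{-2N}$ of them have sum $y$. Hence $\#S\gtrapprox\delta^{-N}$, and by Cauchy–Schwarz $S$ has $\gtrapprox(\#S)^3$ additive quadruples.

Take $S'$ from Balog–Szemerédi–Gowers and put $\Gamma=S'-S'+B_{C\delta}$, with $C$ a large constant. Then $|j\Gamma|_\delta\lessapprox\delta^{-N}$ for fixed $j$. Since $\mu(S')\gtrapprox1$, some translate of $\Gamma$ has $\nu$-mass $\gtrapprox1$. By (a), the projection $\bar\Gamma\subset\mathbb R^N$ has volume $\gtrapprox1$.

Every vertical fibre $T$ of $j\Gamma$ is small, because $|(j+1)\Gamma|_\delta\gtrsim|\bar\Gamma|_\delta|T|_\delta$.

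Choose a maximal $\Sigma\subset\mathbb R^N$ for which the translates of $\bar\Gamma$ by points of $\Sigma$ are disjoint. Then $\Sigma+\bar\Gamma+\bar\Gamma=\mathbb R^N$, and $\#(\Sigma\cap B_R)\lessapprox1$ for $R\lessapprox1$. For each $x$ choose $\sigma(x)\in\Sigma$ and $g_0(x)\in\mathbb R$ with
$$(x-\sigma(x),g_0(x))\in\Gamma+\Gamma.$$
The small fibres of $6\Gamma$ show that $g_0$ is almost additive. They also show that $\{t-g_0(x):(x,t)\in\Gamma\}$ is small. By pigeonholing, there is $t_0$ such that the event
$$|g_0(V(s)\varphi)-f(\tau)\varphi-t_0|\le\delta\tag{4}$$
is dense.

*Step 2: a linear relation for $g_0$.* By Hölder's inequality, (4) holds simultaneously for one $\tau$ and independent copies $\varphi,\varphi_1,\dots,\varphi_r$ on a dense event. Since $\varphi$ is spread, we may also require $|\det(\varphi_1,\dots,\varphi_r)|\gtrapprox1$.

Choose such $\varphi_1,\dots,\varphi_r$ and a dense set $\Phi$ of values of $\varphi$ with the following property. For each $\varphi\in\Phi$, a dense set of $\tau$ satisfies all $r+1$ relations.

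For $t\in\mathbb R^D$ write $V[t]=\sum t_jV_j$. For a function $g$ on $\mathbb R^N$, let $L_g(t)$ be the linear map on $\mathbb R^r$ defined by $L_g(t)\varphi_i=g(V[t]\varphi_i)$. Let $\mathcal S$ be the class of almost additive $g:\mathbb R^N\to\mathbb R$ for which
$$t\longmapsto g(V[t]\varphi)-L_g(t)\varphi\tag{5}$$
is $1$-negligible for every $\varphi\in\Phi$.

We claim that $g_0\in\mathcal S$. The function (5) is almost additive. By (4), it is within $\delta^{1-o(1)}$ of a constant at the points $(s,\dots,s^D)$, for $s$ in a set of $\delta$-covering number $\gtrapprox\delta^{-1}$. The $D$-fold sums of these points have covering number $\gtrapprox\delta^{-D}$, since the power-sum map is boundedly many-to-one and has a Vandermonde Jacobian. Now apply (F2).

The class $\mathcal S$ is closed under bounded linear combinations and bounded dilations of the argument. It therefore contains
$$e_c(x):=g_0(cx)-cg_0(x),\qquad0\le c\le1.$$

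*Step 3: $\mathcal S$ has bounded dimension.* Call $g=(g_1,\dots,g_M)$ *$u$-independent* if no combination $\lambda g$ with $|\lambda|=1$ is $u$-negligible. Fix an integer $l>2N/\gamma$ and put $M_0=rl$. We show that no $g\in\mathcal S^{M_0}$ is $\frac12$-independent.

Suppose $g$ is such a tuple. Let $t,t'$ be independent and uniform in $\delta\mathbb Z^D\cap[0,1]^D$. For each $\varphi\in\Phi$, the values of (5) at $t$ and $t'$ agree to within $\delta$ with probability $\gtrapprox1$. So there are a value $t'$ and a dense set $T$ of values $t$ such that $A_t=L_g(t)-L_g(t')$ satisfies
$$\mathbb P(A_t\varphi\in E)\gtrapprox1\quad(t\in T),\qquad E:=g(B_R)-g(B_R)+B_\delta,$$
for a suitable $R\lessapprox1$.

For every unit $\lambda$, some $t\in T$ has $|\lambda A_t|\ge\delta^{1/2}$. Otherwise (F2) makes each function $t\mapsto\lambda g(V[t]\varphi_i)$ $\frac12$-negligible. By (3), the map $(t_1,\dots,t_r)\mapsto\sum V[t_i]\varphi_i$ has a right inverse of norm $\lessapprox1$. So $\lambda g$ would be $\frac12$-negligible.

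We can therefore choose successively unit vectors $\lambda_j$ and points $t_j\in T$, for $j\le l$, with
$$\lambda_jA_{t_i}=0\quad(i<j),\qquad|\lambda_jA_{t_j}|\ge\delta^{1/2}.$$
Consider $\sum_jA_{t_j}\varphi^{(j)}$, where the $\varphi^{(j)}$ are independent copies of $\varphi$. Applying $\lambda_l,\dots,\lambda_1$ in turn shows that this sum lies in a given $\delta$-ball with probability $\lessapprox\delta^{\gamma l/2}$. But it lies in $lE$ with probability $\gtrapprox1$, and $|lE|_\delta\lessapprox\delta^{-N}$ by (F1). This contradicts the choice of $l$.

*Step 4: every $e_c$ is negligible.* Put $u_M=10^{M-M_0-1}$. Let $M\in\{0,\dots,M_0\}$ be maximal such that some tuple $g=(e_{c_1},\dots,e_{c_M})$ is $u_M$-independent. By Step 3, $M<M_0$. Write $u=u_M$.

By maximality, for each $c$ some unit combination $\lambda_0e_c+\lambda g$ is $10u$-negligible. Independence of $g$ forces $|\lambda_0|>\delta^u$. Hence there is a function $p:[0,1]\to\mathbb R^M$, with $|p|\le\delta^{-u}$, such that $e_c-p(c)g$ is $9u$-negligible uniformly in $c$. To obtain it, choose $p(c)$ at each index to minimize the relevant covering number.

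By independence, if $\lambda g$ is $9u$-negligible then $|\lambda|\le\Delta:=\delta^{8u}$. Now $e_1=0$, and $e_{c+c'}-e_c-e_{c'}$ is $1$-negligible. Therefore
$$|p(1)|\le\Delta,\qquad|p(c+c')-p(c)-p(c')|\le\Delta\quad(c+c'\le1).$$
Let $P=\sup|p|$. For $c\le\frac12$ we get $|p(c)|\le(P+\Delta)/2$. For $c>\frac12$ we get $|p(c)|\le|p(1-c)|+2\Delta$. Thus $P\le5\Delta$, and every $e_c$ is $8u$-negligible. This is the step that fails over $\mathbb C$.

*Step 5: linearity.* Taking $c=\Delta$ gives $|g_0(B_\Delta)|_\Delta\lessapprox1$. So the graph $G$ of $g_0$ over any ball of radius $\lessapprox1$ has $|G|_\Delta\lessapprox\Delta^{-N}$. By Step 4, for fixed $j$ and $c_1,\dots,c_j\in[0,1]$, the sum of dilates satisfies
$$|c_1G+\dots+c_jG|_\Delta\lessapprox\Delta^{-N}.\tag{6}$$

Let $Y=(V(s)\varphi,f(\tau)\varphi+t_0)$, conditioned on (4). Then $Y\in G^{(\delta)}$. Put $a=u/(N+1)$. We claim that $Y$ lies within $\delta^a$ of some affine hyperplane with probability $\gtrapprox1$.

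Otherwise all such probabilities are at most $\delta^{a'}$ for a fixed $a'>0$. Then
$$\int_0^1|\mathbb Ee^{ic\chi Y}|^2\,dc\lesssim\delta^{a'}+\delta^a\qquad(|\chi|\ge\delta^{-2a}).$$
Take $j$ large and average Esseen's inequality over $c_1,\dots,c_j$. For some choice of the $c_i$, the sum $\sum c_iY_i$ of independent copies gives every $\Delta$-ball mass
$$\lesssim\Delta^{N+1}\delta^{-2a(N+1)}=\Delta^N\delta^{6u}.$$
This contradicts (6) and proves the claim.

Let $(\lambda,\lambda_0)$ be a unit normal of the hyperplane. Since $\varphi$ is spread and independent of $\tau$, we get $|\lambda V(s)+\lambda_0f(\tau)|\lessapprox\delta^a$ for a dense set of $\tau$. By (3) and the sublevel estimate, $|\lambda V(s)|\gtrapprox|\lambda|$ for some of these $\tau$. Hence $|\lambda_0|\gtrapprox1$. Take $\Lambda=-\lambda/\lambda_0$ and $\alpha=a/2$. ∎

## 4. Extremal configurations

Fix $n$ and $\beta$. A *configuration* consists of a scale $\delta$, a random line $X=(a,b)\in[-1,1]^{2n}$, and a random variable $\omega$ determining a height $z\in[-1,1]$. We require that the support of $X$ satisfies (1) with $K\lessapprox1$, and that
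$$\iota(X;\omega)=0,\qquad h([z]_1)=1.$$
Put $x=\pi_zX$. The *multiplicity* of the configuration is $h([X]_1\mid[x]_1,\omega)$. Let $\kappa$ be the supremum of all multiplicities.

Suppose Theorem B fails for some $\epsilon$. Take counterexamples with $\delta,\eta\to0$, choose $(X,z)$ uniformly among the pairs with $z\in Z_X$, and put $\omega=z$. This is a configuration of multiplicity at least $\beta+\epsilon$. **So we assume $\kappa>\beta$ and seek a contradiction.**

A configuration has *rank at most $r$* if there are $r$-dimensional subspaces $U=U(\omega)\subset\mathbb R^n$ with $[P_{U^\perp}b]_1\prec([x]_1,\omega)$. Here $P$ denotes orthogonal projection.

At a single index, these requirements are measured by the *defects*
$$\log K,\quad I(X;\omega),\quad\log(1/\delta)-H([z]_1),\quad H([P_{U^\perp}b]_1\mid[x]_1,\omega),$$
each divided by $\log(1/\delta)$. The defects are nonnegative up to $o(1)$. Any sequence of single-index data whose scales and defects tend to zero is a configuration of rank at most $r$.

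By diagonalization, $\kappa$ is attained. Call a configuration attaining it *extremal*. Fix an extremal configuration whose rank $r$ is least possible. Since $\kappa>0$, we have $r\ge1$.

**Lemma 2.** *In an extremal configuration, for fixed $0\le u\le v\le1$,*
$$h([X]_v\mid[X]_u,[x]_1,\omega)=h([X]_v\mid[X]_u,[x]_v,\omega)=\kappa(v-u),\tag{7}$$
$$[P_{U^\perp}b]_v\prec([x]_v,\omega).\tag{8}$$
*Conditioning on an event of probability $\gtrsim1$ preserves extremality and the rank bound.*

**Proof.** Let $u<v$. Condition on $[X]_u=Q$, rescale $Q$ to a unit cube, and use the scale $\delta^{v-u}$. The plank condition is inherited. The next two defects have average $o(1)$ over $Q$, so they are $o(1)$ outside a set of $Q$ of probability $o(1)$. By the definition of $\kappa$, the middle term of (7) is at most $\kappa(v-u)$.

The left term is at most the middle term. By the chain rule, the left terms for $[0,u]$, $[u,v]$ and $[v,1]$ sum to $\kappa$. This proves (7).

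In particular, $\iota([X]_v;[x]_1\mid[x]_v,\omega)=0$. The variable $[P_{U^\perp}b]_v$ has zero entropy given either $([X]_v,\omega)$ or $([x]_1,\omega)$, so (8) follows.

Finally, the indicator of an event has bounded entropy. So the defects remain $o(1)$ on the event, and on its complement if that has probability $\gtrsim1$. The conditional multiplicities are at most $\kappa$ and average to $\kappa$. ∎

Call a unit row vector $\lambda$ *transverse* if its restriction to $U(\omega)$ has norm at least $1/n$.

**Lemma 3.** *There is a fixed $\gamma>0$ with the following property. Fix $0\le u<v\le1$. To each value of $([X]_u,[x]_1,\omega)$ assign $O(\delta^{-\gamma(v-u)})$ slabs in $\mathbb R^n$, of width $O(\delta^v)$ and with transverse normals. Then $b$ lies in one of the assigned slabs with probability $o(1)$.*

**Proof.** Suppose this fails for $\gamma=J^{-2}$, for every integer $J$. Fix $J$ and a counterexample. By Lemma 2 we may assume that $b$ always lies in an assigned slab $S$, with normal $\lambda$.

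Put $w=(v-u)/J$. Round $\lambda$ to accuracy $\delta^w$, obtaining $\lambda'$ with $h(\lambda')\le nw$. Set
$$\omega^+=(\omega,\lambda'),\qquad U^+=U\cap\ker\lambda'.$$
Then $\dim U^+=r-1$. By the chain rule, one of the $J$ consecutive intervals $[u',v']\subset[u,v]$ of length $w$ satisfies
$$\iota([X]_{v'};\omega^+\mid[X]_{u'})\le nw/J.$$
Since $h(S\mid[X]_{u'},[x]_1,\omega)\le w/J$, (7) gives
$$\kappa w-w/J\le h([X]_{v'}\mid[X]_{u'},[x]_1,\omega,S)\le h([X]_{v'}\mid[X]_{u'},[x]_{v'},\omega^+)\le\kappa w.\tag{9}$$

Let $b_Q$ be the slope of the centre of $Q=[X]_{u'}$, and put $\theta=[P_{(U^+)^\perp}(b-b_Q)]_{v'}$. We have $(\lambda-\lambda')(b-b_Q)=O(\delta^{v'})$. Hence $\theta\prec(Q,[x]_1,\omega,S)$. Also $\theta\prec([X]_{v'},\omega^+)$. By (9),
$$h(\theta\mid Q,[x]_{v'},\omega^+)\le w/J.$$

Now condition on $Q$. Replace $X$ by one representative of its conditional support in each cube $[X]_{v'}$, and rescale. At scale $\delta^w$, with $\omega^+$ and $U^+$, the defects have average $O(1/J)$. The multiplicities are bounded and have average at least $\kappa-1/J$.

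By Markov's inequality, some $Q$ has defects $O(J^{-1/2})$ and multiplicity at least $\kappa-O(J^{-1/2})$. Diagonalizing as $J\to\infty$ gives an extremal configuration of rank at most $r-1$, a contradiction. ∎

Fix rational $u\ge0$ and $\varepsilon>0$ with $u+\varepsilon\le1$. Put
$$\mathcal C=(\omega,[X]_u,[x]_{u+\varepsilon}).$$
Let $\psi\in\mathbb R^n$ be the slope component of $\delta^{-u}(\text{centre of }[X]_{u+\varepsilon}-\text{centre of }[X]_u)$. There are sets $G_{\mathcal C}$ such that
$$\mathbb P(\psi\in G_{\mathcal C})=1-o(1),\qquad\mathbb P(\psi\in G_{\mathcal C},\ |\lambda\psi-t|\le\rho\mid\mathcal C)\lessapprox\rho^\gamma\tag{10}$$
for all $\mathcal C$, all transverse $\lambda$, all $t$, and all $\rho\ge\delta^\varepsilon$.

To construct them, fix $a\in(0,\varepsilon]$. For each $\mathcal C$, repeatedly delete slabs of width $\delta^a$ that have a transverse normal and remaining conditional mass at least $\delta^{\gamma a}$. At most $\delta^{-\gamma a}$ slabs are deleted. Lemma 3 with $v=u+a$ shows that the deleted probability is $o(1)$. Now let $a$ range over a net whose mesh tends to zero slowly.

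We will need to restrict $\omega$ to rare events. Let $\mu_\omega$ be the conditional law of $X$.

**Lemma 4.** *There is a set $\Omega$ of values of $\omega$, of probability $1-o(1)$, with the following property. If $\omega$ is given any distribution on $\Omega$ and $X$ is drawn from $\mu_\omega$, then $\iota(X;\omega)=0$ and (7), (8) and (10) still hold.*

**Proof.** Let $\mu$ be the original law of $X$. The relative entropy of $\mu_\omega$ with respect to $\mu$ is nonnegative and has mean $o(\log(1/\delta))$. Its mean under any new distribution bounds the new mutual information. The conditional entropy in (8) and the exceptional probability in (10) are also nonnegative functions of $\omega$ with negligible mean. Apply Markov's inequality to each of these.

View each normalized entropy in (7) as a function of $\omega$. By Lemma 2, its mean on every set of probability $\gtrsim1$ tends to $\kappa(v-u)$. So it converges to that value in probability.

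Discard the exceptional $\omega$ for all rational parameters. Then (7) and (8) extend to real parameters by continuity. ∎

## 5. Proof of Theorem B

### 5.1 Coordinates adapted to the motion of $U$

Put $A=1+n/(\kappa-\beta)$. Fix a rational $k\in(0,\frac14)$ so small that the conditions $w_r=0$ and $w_{j+1}\le A(w_j+2k)$ for $r\le j\le n$ force $w_{n+1}<\frac14$.

Since $h([z]_1)=1$, we can discard probability $o(1)$ so that every $\delta$-interval of heights has probability $\lessapprox\delta$. Condition on $\omega\in\Omega$ and on $z$ lying in an interval $[z_0,z_0+\delta^k]$ of probability $\gtrsim\delta^k$. Put $\zeta=\delta^{-k}(z-z_0)$. Then $\zeta$ lies in each interval of length $\rho\ge\delta^{1-k}$ with probability $\lessapprox\rho$.

From now on, "dense" refers to this conditional law. The bound on $\zeta$ and the conclusions of Lemma 4 survive every dense restriction of $\omega$.

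For a set $\Omega'$ of values of $\omega$, let $\mathcal K(\Omega')$ be the convex hull of $B_{\delta^{1/4}}$ and the sets $U(\omega)\cap B_1$, $\omega\in\Omega'$. Choose a dense $\Omega'$ maximizing $\lim\log_\delta|\mathcal K(\Omega')|$. The maximum is attained by diagonalization. Restrict to $\Omega'$.

For every dense $\Omega''\subset\Omega'$, we have $|\mathcal K(\Omega'')|\gtrapprox|\mathcal K(\Omega')|$. These are nested symmetric convex bodies, so
$$\mathcal K(\Omega'')\supset\delta^{o(1)}\mathcal K(\Omega').\tag{11}$$

Use the axes of the John ellipsoid of $\mathcal K(\Omega')$ as coordinates in $\mathbb R^n$, keeping the old grids in $[X]_u$ and $[x]_u$. The axes have lengths $\delta^{w_l+o(1)}$, with fixed $0\le w_1\le\dots\le w_n\le\frac14$.

After restricting to a fixed proportion of $\omega$, the largest $r\times r$ minor of an orthonormal frame of $U(\omega)$ always uses the same rows. These rows have $w_l=0$, and we list them first. By Cramer's rule, $U(\omega)$ is the image of an $n\times r$ matrix $F(\omega)$ whose top block is the identity and whose entries are at most $1$ in absolute value. In particular, unit covectors in the first $r$ coordinates are transverse.

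Write the $l$-th row of $F$ as $\delta^{w_l}f_l(\omega)$. Then $|f_l|\lessapprox1$.

Put $w_{n+1}=\frac14$. By the choice of $k$, there is $m\in\{r,\dots,n\}$ with
$$w_{m+1}>A(w_m+2k).\tag{12}$$
Apply (11) to the covector $(\lambda_l\delta^{-w_l})_{l\le m}$. Since $w_m<\frac14$, the ball $B_{\delta^{1/4}}$ contributes negligibly. So for every dense $\Omega''$,
$$\max_{\omega\in\Omega''}\Big|\sum_{l\le m}\lambda_lf_l(\omega)\Big|\gtrapprox|\lambda|.\tag{13}$$

Define
$$\xi=b-F(\omega)b_{\le r},\qquad y_l=\delta^{-k-w_l}x_l,\qquad\sigma_l=\delta^{-w_l}\xi_l,\qquad\mathcal D_u=(\omega,[y]_u,[\sigma]_u).$$
The vector $\xi$ is a bounded linear function of $P_{U^\perp}b$. So (8) gives
$$[\xi]_v\prec([x]_v,\omega).\tag{14}$$

### 5.2 A random walk on lines

For two values $\omega,\tau$ of the parameter and $\varphi\in\mathbb R^r$, define the *increment* of $(y,\sigma)$ by
$$\dot y_l=(\zeta(\omega)-\zeta(\tau))f_l(\tau)\varphi,\qquad\dot\sigma_l=(f_l(\tau)-f_l(\omega))\varphi.\tag{15}$$

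**Lemma 5.** *Fix an integer $q$ and rationals $u\ge0$ and $0<\varepsilon\le k$, with $u+\varepsilon\le\frac12$. Let $Y$ consist of some of the coordinates of $(y,\sigma)$.*

*There are a value $\omega$ and a vector $\varphi$, $\gamma$-spread at scale $\delta^\varepsilon$, with the following property. Let $\tau$ have the law of the parameter and be independent of $\varphi$. Let $\nu$ be the law of the increment $\dot Y$. Then some $\delta^\varepsilon$-ball has $\nu^{*q}$-mass*
$$\gtrapprox\delta^{\,h([Y]_{u+\varepsilon}\mid\mathcal D_u)}.$$

**Proof.** Let $\tau$ be a conditionally independent copy of $\omega$ given $X$. Then
$$\iota(X,\omega;\tau)=\iota(X,\tau;\omega)=0.$$
Write $x^\tau,\xi^\tau$ for the quantities $x,\xi$ formed with $\tau$. With $\mathcal C$ and $\psi$ as in (10), put
$$\mathcal A=(\mathcal C,[x]_1,[\xi]_1),\qquad\mathcal R=(\mathcal C,\tau,[x^\tau]_1,[\xi^\tau]_1).$$

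*One step.* Given $\mathcal A$, sample $(X,\tau)$ from its conditional law. Then sample $X'$ from the conditional law of $X$ given $\mathcal R$. Form $\mathcal A'$ and $\psi'$ from $(X',\omega)$. The triple $(X',\omega,\tau)$ has the same law as $(X,\omega,\tau)$. So $\mathcal A\mapsto\mathcal A'$ is a stationary Markov step, and it preserves $\mathcal C$.

Since $X$ and $X'$ share $\mathcal R$,
$$b'-b=F(\tau)(b'-b)_{\le r}+O(\delta),\qquad x'-x=(z(\omega)-z(\tau))(b'-b)+O(\delta).$$
Thus $(y,\sigma)$ changes by $\delta^u$ times (15), with $\varphi=(\psi'-\psi)_{\le r}$, up to an error $\lessapprox\delta^{u+\varepsilon}$.

*Near independence.* By (7) and (14), $\iota(\psi;\mathcal A\mid\mathcal C)=0$.

Next, $x=x^\tau+(z(\omega)-z(\tau))b$ and $\varepsilon\le k$. Together with (14), this gives $\mathcal R\prec(\omega,\tau,[X]_u,[x^\tau]_1)$. Using $\iota(X,\tau;\omega)=0$ and (7) for $\tau$, we obtain
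$$h([X]_{u+\varepsilon}\mid\mathcal R)=\kappa\varepsilon=h([X]_{u+\varepsilon}\mid\mathcal C).$$
Hence $\iota(\psi';\mathcal R\mid\mathcal C)=0$.

Let $\mathsf Q_{\mathcal C}$ be the product of the law of $\tau$ and two copies of the law of $\psi$ given $\mathcal C$. Consider the relative entropy of the law of $(\tau,\psi,\psi')$ given $\mathcal A$, with respect to $\mathsf Q_{\mathcal C}$. By the chain rule and data processing, its mean is at most
$$I(\psi;\mathcal A\mid\mathcal C)+I(\tau;X,\omega)+I(\psi';\mathcal R\mid\mathcal C)=o(\log(1/\delta)).$$

*Several steps.* Run the stationary chain for $q$ steps from $\mathcal A_0$. By the chain rule and convexity, the law of the $q$ triples given $\mathcal A_0$ has mean relative entropy $o(\log(1/\delta))$ with respect to $\mathsf Q_{\mathcal C}^{\otimes q}$. The negative part of a log-likelihood ratio has bounded mean. So there is an event $\mathcal G$ of probability $1-o(1)$ on which:

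* the likelihood ratio is $\lessapprox1$;
* all the $\psi$ and $\psi'$ lie in $G_{\mathcal C}$;
* $\mathbb P(\psi\in G_{\mathcal C}\mid\mathcal C)\ge\frac12$.

For each $\mathcal C$ satisfying the last condition, take two independent samples of $\psi_{\le r}$ conditioned on $\mathcal C$ and on $\psi\in G_{\mathcal C}$. Let $\varphi$ be their difference. It is $\gamma$-spread by (10).

Let $p$ be the largest $\nu^{*q}$-mass of a $\delta^\varepsilon$-ball, over all these $\mathcal C$. Let $Y^*$ be the value of $Y$ on the last line of the walk. The state $\mathcal A$ determines $(y,\sigma)$ to within $O(\delta^{1/2})$. So for every cube $Q$,
$$\mathbb P(\mathcal G,\ [Y^*]_{u+\varepsilon}=Q\mid\mathcal A_0)\lessapprox p.$$
It follows that $h([Y^*]_{u+\varepsilon}\mid\mathcal A_0)\ge\lim\log_\delta p$.

On the other hand, $(y,\sigma)$ has moved by $\lessapprox\delta^u$. So the final value of $\mathcal D_u$ has zero entropy given $\mathcal A_0$. By stationarity,
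$$h([Y^*]_{u+\varepsilon}\mid\mathcal A_0)\le h([Y]_{u+\varepsilon}\mid\mathcal D_u).\qquad∎$$

### 5.3 The motion is polynomial

**Lemma 6.** *Let $r\le i\le m$. After a dense restriction of $\omega$, there are a fixed rational $\varepsilon\in(0,k]$ and polynomial rows $P_1,\dots,P_i$, of degree at most $i-r$ and with coefficients $\lessapprox1$, such that*
$$|f_l(\omega)-P_l(\zeta(\omega))|\le\delta^\varepsilon\qquad(l\le i).\tag{16}$$
*Moreover, for rational $u\ge0$ with $u+\varepsilon\le\frac12$,*
$$h([y_{\le i}]_{u+\varepsilon}\mid\mathcal D_u)\ge i\varepsilon.\tag{17}$$

**Proof.** We first show that (16) implies (17). Let $P$ be the matrix with rows $P_l$, and put
$$s=\zeta(\tau)-\zeta(\omega),\qquad V(s)=-sP(\zeta(\omega)+s).$$
Then $\dot y_{\le i}=V(s)\varphi+O(\delta^\varepsilon)$. By (13) and (16), $V$ satisfies (3) with $N=i$. Lemma 5 and Proposition 1(a), applied at scale $\delta^\varepsilon$, give (17).

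We prove (16) by induction. For $i=r$ the rows are constant. Assume it holds for some $i<m$. Put $w=w_{i+1}$ and choose an integer $J\ge1$ with $w\le J\varepsilon\le\frac12$.

For $l>i$, $\mathcal D_0$ determines $x_l$ to within $\delta^{k+w_l}\le\delta^{w+\varepsilon}$. For $l\le i$, the cube $[y_{\le i}]_{J\varepsilon}$ determines $x_l$ at least as accurately. So by (14),
$$[\sigma_{i+1}]_\varepsilon\prec(\mathcal D_0,[y_{\le i}]_{J\varepsilon}).$$
For $j\ge1$ we also have $(\mathcal D_0,[y_{\le i}]_{j\varepsilon},[\sigma_{i+1}]_\varepsilon)\prec\mathcal D_{j\varepsilon}$. The chain rule therefore gives
$$\begin{aligned}iJ\varepsilon&\ge h([y_{\le i}]_{J\varepsilon},[\sigma_{i+1}]_\varepsilon\mid\mathcal D_0)\\&\ge h([y_{\le i}]_\varepsilon,[\sigma_{i+1}]_\varepsilon\mid\mathcal D_0)+\sum_{j=1}^{J-1}h([y_{\le i}]_{(j+1)\varepsilon}\mid\mathcal D_{j\varepsilon}).\end{aligned}$$
By (17), the vector $Y=(y_{\le i},\sigma_{i+1})$ satisfies $h([Y]_\varepsilon\mid\mathcal D_0)\le i\varepsilon$.

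Apply Lemma 5 to $Y$, with $u=0$ and $3q$ steps. This verifies the hypothesis of Proposition 1(b) at scale $\delta^\varepsilon$, for one value $\omega$ and $f(\tau)=f_{i+1}(\tau)-f_{i+1}(\omega)$. Hence, on a dense set of $\tau$,
$$f_{i+1}(\tau)=f_{i+1}(\omega)+\Lambda V(\zeta(\tau)-\zeta(\omega))+O(\delta^{\alpha\varepsilon}).$$
Restrict to that set and decrease $\varepsilon$. This gives (16) for $i+1$. ∎

### 5.4 Too many lines in a plank

Apply Lemma 6 with $i=m$. Put $w=w_{m+1}$ and $J=\lfloor(w-w_m-k)/\varepsilon\rfloor$. Then $[y_{\le m}]_{J\varepsilon}\prec[x]_w$. Summing (17) gives
$$h([x]_w\mid\mathcal D_0)\ge mJ\varepsilon\ge m(w-w_m-2k).$$
Also $\mathcal D_0\prec([x]_1,\omega)$, so (7) gives $h([X]_w\mid[x]_w,\mathcal D_0)\ge\kappa w$. Adding these,
$$h([X]_w\mid\mathcal D_0)\ge(m+\kappa)w-n(w_m+2k).$$

On the other hand, let $l>m$. Then $\mathcal D_0$ determines $x_l$ and $\xi_l$ to within $\delta^w$, and the $l$-th row of $F$ has norm $\lessapprox\delta^w$. So $\mathcal D_0$ determines $b_l$ and $a_l=x_l-zb_l$ to within $\delta^{w-o(1)}$.

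Let $W$ be the span of the first $m$ coordinate vectors. Given $\mathcal D_0$, the line $X$ lies in $\lessapprox1$ translates of $(W\times W)^{(\delta^w)}$. The plank condition gives
$$h([X]_w\mid\mathcal D_0)\le(m+\beta)w.$$
Thus $(\kappa-\beta)w_{m+1}\le n(w_m+2k)$, contradicting (12). Theorem B is proved. ∎

## 6. Proofs of Theorems A and C

**Proof of Theorem A.** Let $L$ be the set of parameters of $\mathbb T$. Regularity gives $\#\mathbb T=\delta^{-nt+O(\eta)}$.

Consider a plank as in (1), with $\dim W=m$. Each of its points in $L$ has at least $\delta^\eta(\rho/\delta)^{nt}$ tubes within parameter distance $O(\rho)$. All these tubes lie in one convex set of volume $\lesssim R^m\rho^{n-m}$. So the left side of (1) is at most $\delta^{-O(\eta)}(R/\rho)^{mt}$. The plank condition therefore holds with $\beta=n\max(t-1,0)$.

Discard the $\delta$-cubes in which $\bigcup Y(T)$ has density below $\delta^{2\eta}$. This removes only $O(\delta^{2\eta})|T|$ from each shading. Pass to a $\delta$-separated subset of $L$ carrying a $\delta^{O(\eta)}$ fraction of the shading. Let $Z_X$ be the set of heights of the remaining shaded cubes on $T_X$.

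Theorem B, with $\epsilon/2$ in place of $\epsilon$, gives
$$\Big|\bigcup Y(T)\Big|\ge\delta^{n+1}\,\delta^{\beta+\epsilon/2-1-nt+O(\eta)}.$$
Since $n+\beta-nt=n\max(1-t,0)$, the theorem follows. ∎

**Proof of Theorem C.** Suppose the exceptional set has measure greater than $\delta^\eta$. Implicit constants may depend on $\Pi$.

*Reduction to one parameter.* Fix an integer $e>\max(1,n\deg\Pi)$ and put $c(t)=(t,t^e,\dots,t^{e^{p-1}})$. By Fubini, there is $z^0\in[-1,1]^p$ such that $z^0+c(t)$ is exceptional for a set of $t\in[0,1]$ of measure $\gtrsim\delta^\eta$. Write
$$\Pi_{z^0+c(t)}=A(t)=\sum_{j=0}^Dt^jA_j.$$
This substitution is injective on polynomials of degree less than $e$, and it preserves their norms up to constants. In particular, $\max_j|A_j\xi|\gtrsim|\xi|$ for $\xi\in\mathbb R^N$.

If a convex set $\mathcal K$ has John ellipsoid a translate of $MB_1$, then $|\Pi_z\mathcal K|_\rho$ is comparable to $1$ plus the sum of the absolute values of the minors of $\Pi_zM/\rho$. So (2) holds, up to a constant, with $\max_{t\in[0,1]}|A(t)\mathcal K|_\rho$ on the right.

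*Reduction to lines.* We use the companion linearization of a matrix polynomial. For $Y=(Y_1,\dots,Y_D)\in\mathbb R^{nD}$, put $Y_0=Y_{D+1}=0$. Define $\mathcal J(\xi,Y)=(a,b)$ by
$$a_j=A_j\xi-Y_j,\qquad b_j=Y_{j+1}\qquad(0\le j\le D).$$
The linear map $\mathcal J$ is bi-Lipschitz onto its image. For $t\in[0,1]$, the map $Y\mapsto\pi_t\mathcal J(\xi,Y)$ is a bi-Lipschitz bijection onto
$$\Big\{(x_0,\dots,x_D):\sum_jt^jx_j=A(t)\xi\Big\}.\tag{18}$$
Let $L=\mathcal J\big(E\times(\delta\mathbb Z\cap[0,1])^{nD}\big)$.

*The plank condition.* The preimage of a plank in (1) lies in a translate of the symmetric convex body
$$\mathcal B=\mathcal J^{-1}\big(B_{2R}\cap(W\times W)^{(2\rho)}\big).$$
This body contains a ball of radius $\gtrsim\rho$ and has diameter $\lesssim R$. Let $\mathcal K$ be its projection to $\mathbb R^N$, and let $\mathcal K'$ be its section at $\xi=0$. By (2) and then (18), the left side of (1) is
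$$\lesssim\delta^{-\eta}(R/\rho)^\beta\max_t|A(t)\mathcal K|_\rho\,|\mathcal K'|_\rho\lesssim\delta^{-\eta}(R/\rho)^\beta\max_t|\pi_t\mathcal J(\mathcal B+\mathcal B)|_\rho.$$
The last set lies in $B_{CR}\cap W^{(C\rho)}$. So $L$ satisfies (1) with $K\lesssim\delta^{-\eta}$.

*Conclusion.* For $\gtrsim\delta^{\eta-1}$ values $t\in\delta\mathbb Z\cap[0,1]$, there is $E_t\subset E$ with
$$\#E_t\ge\delta^\eta\#E,\qquad|A(t)E_t|_\delta\lesssim\delta^{\beta+\epsilon}\#E.$$
Assign to the line $\mathcal J(\xi,Y)$ the heights $t$ with $\xi\in E_t$. This gives $\gtrsim\delta^{2\eta-1}\#L$ incidences. By (18), their union has $\delta$-covering number $\lesssim\delta^{\beta+\epsilon-1}\#L$.

Split $L$ into boundedly many $\delta$-separated pieces of diameter at most $1$, and translate the piece with the most incidences to the origin. For small $\eta$, this contradicts Theorem B with $\epsilon/2$ in place of $\epsilon$. ∎
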